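\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\E}{\mathcal{E}_\alpha}
\DeclareMathOperator{\inte}{int}

\title[Convex ancient solutions to $\alpha$-CSF]{Classification of convex ancient flows by all powers of curvature in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10, 53A04; Secondary 35K55}

\begin{document}

\begin{abstract}
We complete the classification of convex ancient solutions to the flow of plane curves by the power $\alpha>0$ of curvature. For every $\alpha>\frac13$ there is, up to the symmetries of the equation, exactly one closed solution other than the shrinking circle. It sweeps out the plane if and only if $\alpha\le\frac12$. This settles three conjectures of Choi and Sun. For every $\alpha>0$, a non-compact solution is a line or a translator.
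\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha>0$. A family of complete connected convex curves $\Gamma_t=\partial\Omega_t\subset\R^2$ is an $\alpha$-curve shortening flow ($\alpha$-CSF) if, up to tangential motion,
\begin{equation}\label{eq:flow}
\partial_t\mathbf X=\kappa^\alpha\,\mathbf N ,
\end{equation}
where $\mathbf X$, $\kappa$ and $\mathbf N$ are the position vector, the curvature and the inner unit normal. We assume that the closed convex sets $\Omega_t$ have interior points and vary continuously, locally in the Hausdorff distance. We also assume that the curves are locally graphs $y=f(x,t)$ with $f,f_x,f_{xx},f_t$ continuous. The curvature may vanish, which matters when $\alpha>1$. The equation is invariant under rigid motions, time translations and the parabolic dilations $\Omega_t\mapsto\lambda\Omega_{\lambda^{-1-\alpha}t}$. Flows related by these operations will be called \textbf{equivalent}.

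\medskip

A flow is \textbf{ancient} if it is defined on a time interval $(-\infty,T)$. For $\alpha=1$, Daskalopoulos--Hamilton--Sesum \cite{DHS} proved that the closed convex ancient flows are the shrinking circle and the Angenent oval. See Wang \cite{Wang} for flows that sweep out the plane, and Bourni--Langford--Tinaglia \cite{BLT} for non-compact flows. Chen \cite{Chen2} showed for $\alpha>\frac12$ that a closed convex ancient flow is a shrinking circle or stays in a slab. Bourni--Clutterbuck--Nguyen--Stancu--Wei--Wheeler \cite{BCNSWW} constructed an ancient oval in a slab for $\alpha\in(\frac12,1)$ and proved its uniqueness for $\alpha\in(\frac23,1)$. They also showed that non-compact convex ancient flows are translating when $\alpha\in(\frac12,1]$. In the affine invariant case $\alpha=\frac13$ the closed solutions are shrinking ellipses \cite{Chen1}; see also \cite{LT}. For the Gauss curvature flow in higher dimensions, see the recent classification by Wang--Zhu \cite{WZ}.

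\medskip

The entropy of Andrews--Guan--Ni \cite{AGN} of a convex body $K$ is
\[
\E(K)=\sup_{z\in \inte K}\frac{\alpha}{\alpha-1}\log\Big(\frac1{2\pi}\int_{\Sp}u_{K-z}^{1-\frac1\alpha}\,d\theta\Big)-\frac12\log\frac{|K|}{\pi},
\]
where $u_K$ is the support function of $K$. For $\alpha=1$ the first term is replaced by the mean of $\log u_{K-z}$. The entropy does not increase along the flow, and a closed ancient flow has \textbf{finite entropy} if $\E(\Omega_t)$ stays bounded as $t\to-\infty$. For $\alpha<\frac13$, Choi and Sun \cite{CS1} constructed finite-dimensional families of such flows emanating from the closed shrinkers. They then proved the following.

\begin{theorem}[Choi--Sun \cite{CS2}]\label{thm:CS}
If $\alpha<\frac13$, every closed convex ancient $\alpha$-CSF has finite entropy and is equivalent to a member of the families in \cite{CS1}. If $\alpha>\frac13$, every smooth closed convex ancient $\alpha$-CSF with finite entropy is a shrinking circle.
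\end{theorem}

This leaves the flows of infinite entropy. Conjectures 1, 2 and 3 of \cite{CS2} concern them in the ranges $(\frac13,\frac12]$, $(\frac12,\frac23]$ and $(1,\infty)$. In the first range even their existence was open. Our first theorem treats all $\alpha>\frac13$ at once.

\begin{theorem}\label{thm:closed}
Let $\alpha>\frac13$. Up to equivalence, there is exactly one closed convex ancient $\alpha$-CSF which is not a shrinking circle. It has infinite entropy and two perpendicular axes of symmetry. Moreover:
\begin{enumerate}
\item If $\frac13<\alpha\le\frac12$, it is smooth and strictly convex, and it sweeps out the whole plane.
\item If $\frac12<\alpha\le1$, it is the oval of \cite{BCNSWW}, which sweeps out a slab.
\item If $\alpha>1$, then for very negative times it consists of two translating caps joined by two segments. In particular it is not smooth.
\end{enumerate}
\end{theorem}

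Thus the three conjectures hold. The first one is phrased in terms of a one-parameter family; the only parameter left after rigid motions and parabolic dilations is the extinction time. Part (1) also shows that the bound $\alpha>\frac12$ in Chen's dichotomy is sharp. The theorem covers closed viscosity solutions as well; see Remark \ref{rem:weak}.

Our second theorem removes the assumption that the curves are closed.

\begin{theorem}\label{thm:noncompact}
Let $\alpha>0$. A non-compact convex ancient $\alpha$-CSF is either a static line or a translator with nonzero curvature, and the latter is unique up to equivalence.
\end{theorem}

The translators were described by Urbas \cite{Urbas}. Together with Theorem \ref{thm:CS} and \cite{Chen1}, our results determine all convex ancient $\alpha$-CSFs; see Table \ref{table}.

\begin{table}[ht]
\begin{tabular}{c|l|l}
\hline
$\alpha$ & closed & non-compact\\ \hline
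$(0,\frac13)$ & the families of \cite{CS1} & line, translator\\[2pt]
$\frac13$ & ellipses & line, translator\\[2pt]
$(\frac13,\frac12]$ & circle, one oval sweeping the plane & line, translator\\[2pt]
$(\frac12,1]$ & circle, one oval in a slab & line, translator\\[2pt]
$(1,\infty)$ & circle, one oval with flat sides & line, translator\\[2pt] \hline
\end{tabular}
\medskip
\caption{All convex ancient $\alpha$-CSFs.}\label{table}
\end{table}

The uniqueness proof in \cite{BCNSWW} needs the length of the oval up to a bounded error, and this is the source of the restriction $\alpha>\frac23$. We use no asymptotic expansion. Instead we show that ancient ovals cross one another as ellipses do. A continuous function on $\Sp$ \emph{changes sign at most four times} if there are no six points, in cyclic order, at which it takes nonzero values of alternating signs.

\begin{theorem}\label{thm:four}
Let $\alpha>\frac13$, and let $u_1,u_2$ be the support functions of two closed convex ancient $\alpha$-CSFs, neither of which is a shrinking circle. Then $u_1(\cdot,t)-u_2(\cdot,t)$ changes sign at most four times whenever both are defined.
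\end{theorem}

The reason is that six sign changes would survive a small rotation of one flow. After such a rotation, the two curves are thin needles pointing in different directions at some very early time. These have only four common supporting lines, and by Sturm's theorem the number of sign changes cannot increase afterwards. Symmetry and uniqueness follow by applying Theorem \ref{thm:four} to reflected, translated and dilated copies of the flows.

The paper is organized as follows. Section \ref{sec:barriers} collects known results and constructs a barrier. In Section \ref{sec:crossings} we prove Theorem \ref{thm:four}. Theorems \ref{thm:closed} and \ref{thm:noncompact} are proved in Sections \ref{sec:ovals} and \ref{sec:noncompact}.

\section{Barriers and approximations}\label{sec:barriers}

Let $\nu(\theta)=(\cos\theta,\sin\theta)$. For a closed convex set $K$ we write
\[
H_K(\xi)=\sup_{z\in K}\langle z,\xi\rangle,\qquad u_K(\theta)=H_K(\nu(\theta)).
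\]
A \emph{convex body} is a compact convex set with interior points. We call it \emph{smooth} if its boundary is $C^\infty$ and has positive curvature. Its diameter is $d(K)$, its minimal width is $w(K)$, and $\varrho(K)=d(K)/w(K)$. The closed disc of radius $r$ about the origin is $B_r$.

Along any $\alpha$-CSF the sets $\Omega_t$ decrease. For a flow of smooth bodies, $u(\cdot,t)=u_{\Omega_t}$ satisfies $u_{\theta\theta}+u=\kappa^{-1}$ and
\begin{equation}\label{eq:u}
u_t=-(u_{\theta\theta}+u)^{-\alpha}.
\end{equation}
The circle which vanishes at time $0$ has radius
\[
R(t)=\big(-(1+\alpha)t\big)^{\frac1{1+\alpha}} .
\]

\begin{lemma}\label{lem:comparison}
Let $\Omega_t$, $t_0\le t\le t_1$, be an $\alpha$-CSF with support function $u$. Let $J$ be $\Sp$ or a compact interval, and let $U$ be a smooth function on $J\times[t_0,t_1]$ with $U_{\theta\theta}+U>0$.
\begin{enumerate}
\item Suppose that $U_t\ge-(U_{\theta\theta}+U)^{-\alpha}$, that $u$ is finite and continuous on $J\times[t_0,t_1]$, and that $u<U$ on the parabolic boundary. Then $u\le U$ on $J\times[t_0,t_1]$.
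\item Suppose that $J=\Sp$ and $U_t\le-(U_{\theta\theta}+U)^{-\alpha}$, and let $M_t$ be the body with support function $U(\cdot,t)$. If $M_{t_0}\subset\inte\Omega_{t_0}$, then $M_t\subset\Omega_t$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $U$ by $U(\theta,t_0+\mu(t-t_0))$ with $\mu$ close to $1$, where $\mu<1$ in (1) and $\mu>1$ in (2). This makes the differential inequalities strict, and we let $\mu\to1$ at the end.

In (1), let $(\theta_*,t_*)$ be a first point where $u=U$, and let $z\in\Gamma_{t_*}$ have outer normal $\nu(\theta_*)$. Then $\langle z,\nu(\theta)\rangle\le U(\theta,t_*)$ near $\theta_*$, with equality at $\theta_*$. Hence $z=U\nu+U_\theta\nu_\theta$, and $\Gamma_{t_*}$ touches the arc with support function $U(\cdot,t_*)$ from inside at $z$. Comparing velocities and curvatures at $z$ gives
\[
\kappa^\alpha\le-U_t<(U_{\theta\theta}+U)^{-\alpha}\le\kappa^\alpha,
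\]
which is absurd. In (2), the reverse inequalities hold at a first contact of $M_t$ with $\Gamma_t$.
\end{proof}

We use the following result on closed flows. For $\alpha>1$ and curves that are not strictly convex, see also \cite[Theorem 1.4]{HW}.

\begin{theorem}[Andrews \cite{A98,A03}]\label{thm:andrews}
For every convex body $K$ there is a closed $\alpha$-CSF $K_t$, $0<t<T(K)<\infty$, which converges to $K$ as $t\to0$ and to a point $z$ as $t\to T(K)$. The bodies $K_t$ are smooth if $K$ is smooth or $\alpha\le1$. If $\alpha>\frac13$, then $(K_t-z)/R(t-T(K))\to B_1$ as $t\to T(K)$.
\end{theorem}

Two closed flows which start from bodies $K\subset\inte K'$ remain nested. To see this, place a smooth body between them and apply Lemma \ref{lem:comparison}. In particular, if $0\in\inte K$, $\lambda>1$, $\lambda^{-1}K\subset\inte K'$ and $K'\subset\inte(\lambda K)$, then
\begin{equation}\label{eq:sandwich}
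\lambda^{-1}K_{\lambda^{1+\alpha}t}\subset K'_t\subset\lambda K_{\lambda^{-1-\alpha}t}.
\end{equation}
Hence the flow starting from $K$ is unique, and both $T(K)$ and $K_t$ depend continuously on $K$. Closed flows will always be continued up to their extinction time.

\begin{remark}\label{rem:weak}
The same argument applies to any continuous family of convex bodies which satisfies the comparison principle with smooth closed flows. Thus a closed convex viscosity solution is one of the flows of Theorem \ref{thm:andrews}.
\end{remark}

Suppose that a closed flow vanishes at the origin at time $0$. A convex body contains a disc of radius $w/3$ and lies in a disc of radius $d$. Comparison with circles therefore gives
\begin{equation}\label{eq:size}
0\in\Omega_t,\qquad w(\Omega_t)\le3R(t),\qquad d(\Omega_t)\ge R(t).
\end{equation}
By Blaschke's selection theorem, a sequence of bodies of the form $\Omega_t/R(t)$ with bounded $\varrho$ has a subsequence converging to a convex body.

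We need three more known facts.

\medskip
\noindent\emph{Harnack inequality} \cite{Chow,A94}. For a flow of smooth bodies starting at time $t_0$, and for each fixed $\theta$,
\begin{equation}\label{eq:harnack}
t\mapsto(t-t_0)^{-\frac1{1+\alpha}}(u_{\theta\theta}+u)(\theta,t)\quad\text{is nonincreasing}.
\end{equation}
By \eqref{eq:u}, this says that $u(\theta,t)$ is a concave function of $(t-t_0)^{\frac1{1+\alpha}}$.

\medskip
\noindent\emph{Entropy} \cite[Corollary 2.2, Theorem 3.1, Lemma 4.3]{AGN}. The functional $\E$ is invariant under similarities, continuous in the Hausdorff distance, and nonincreasing along flows of smooth bodies. By \eqref{eq:sandwich} it is nonincreasing along all closed flows. If $\alpha>\frac13$, then $\E\ge0$, with equality exactly for discs.

\medskip
\noindent\emph{Sturm's theorem} \cite{Ang}. If $v$ is a smooth solution of $v_t=a(v_{\theta\theta}+v)$ on $\Sp\times[t_0,t_1]$, where $a>0$ is smooth, then the number of sign changes of $v(\cdot,t)$ is nonincreasing. By the mean value formula, this applies to the difference of two solutions of \eqref{eq:u} given by smooth bodies.

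\medskip
The next lemma says that the middle of a long strip hardly moves.

\begin{lemma}\label{lem:strip}
Given $\alpha,\tau>0$ and $0<\rho'<\rho$, there is $L>0$ with the following property. If an $\alpha$-CSF satisfies $[-L,L]\times[-\rho,\rho]\subset\Omega_{t_0}$, then $B_{\rho'}\subset\Omega_t$ for all $t\in[t_0,t_0+\tau]$ at which it is defined. In particular, a closed flow exists beyond time $t_0+\tau$.
\end{lemma}

\begin{proof}
Fix $b$ with $\rho'<2b<\rho$. For $a\ge b$ put
\[
k=(a^2\cos^2\theta+b^2\sin^2\theta)^{1/2},\qquad h=k+b .
\]
Then $h$ is the support function of the Minkowski sum $M$ of an ellipse and a disc. We have $B_{2b}\subset M\subset(-L,L)\times(-\rho,\rho)$ with $L=a+2b$, and
\[
h_{\theta\theta}+h=a^2b^2k^{-3}+b .
\]
Considering separately the cases $k\ge\sqrt a$ and $k\le\sqrt a$, we find
\[
\eta:=\max_{\Sp}\frac{(h_{\theta\theta}+h)^{-\alpha}}{h}\le\max\Big\{\frac{b^{-\alpha}}{\sqrt a},\ \frac{(b^2\sqrt a)^{-\alpha}}{b}\Big\}.
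\]
So $\eta\to0$ as $a\to\infty$. Define $\mu(t)$ by $\mu^{1+\alpha}=1-(1+\alpha)\eta(t-t_0)$. The function $U=\mu h$ satisfies
\[
U_t=-\eta\mu^{-\alpha}h\le-(U_{\theta\theta}+U)^{-\alpha}.
\]
By Lemma \ref{lem:comparison}, $\mu(t)M\subset\Omega_t$. For large $a$ we have $2b\mu(t_0+\tau)\ge\rho'$, and the lemma follows.
\end{proof}

\section{Crossings of closed ancient solutions}\label{sec:crossings}

In this section and the next, $\alpha>\frac13$. An \emph{ancient oval} is a closed convex ancient $\alpha$-CSF which is not a shrinking circle. We first show that ancient ovals are thin at early times. For smooth flows the first assertion below is essentially the second part of Theorem \ref{thm:CS}, and the entropy argument is that of \cite{CS2}.

\begin{proposition}\label{prop:thin}
If an ancient oval vanishes at the origin at time $0$, then
\[
\varrho(\Omega_t)\to\infty\qquad\text{and}\qquad w(\Omega_t)/R(t)\to0\qquad\text{as }t\to-\infty .
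\]
\end{proposition}

\begin{proof}
Let $t_j\to-\infty$ and $K^j=\Omega_{t_j}/R(t_j)$, so that $T(K^j)=\frac1{1+\alpha}$.

Suppose that $\varrho(K^j)$ is bounded. After passing to a subsequence, $K^j$ converges to a convex body $K$, and $T(K)=\frac1{1+\alpha}$. Given $\varepsilon>0$, Theorem \ref{thm:andrews} provides $s<T(K)$ with $\E(K_s)<\varepsilon$. Then $\E(K^j_s)<\varepsilon$ for large $j$. Now $K^j_s$ is a dilate of the slice of $\Omega$ at time $(1-(1+\alpha)s)t_j$, and these times tend to $-\infty$. By monotonicity, $\E(\Omega_t)<\varepsilon$ for all $t$. As $\varepsilon$ is arbitrary, every $\Omega_t$ is a disc, a contradiction. This proves the first assertion.

Every convex body contains a rectangle with sides $d/2$ and $w/4$. Indeed, such a rectangle fits in the triangle spanned by a diameter and a point at distance at least $w/2$ from its line. If $w(K^j)\ge c>0$, then $d(K^j)\to\infty$ by the first assertion. Lemma \ref{lem:strip} then gives $T(K^j)\to\infty$, which is false.
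\end{proof}

Next we show that the extinction point is far from both ends of a thin body. Estimates of this kind also play a central role in \cite{Wang,WZ}.

\begin{lemma}\label{lem:tips}
Suppose that a closed $\alpha$-CSF vanishes at the origin at time $0$. Let $e,n$ be orthonormal vectors, and assume that $H_{\Omega_t}(\pm n)\le w$ for some $t<0$ and $w>0$. Then
\[
H_{\Omega_t}(\pm e)\ge R(t)-4w .
\]
\end{lemma}

\begin{proof}
After a rotation it suffices to estimate $a=u(0,t)$, assuming $u(\pm\frac\pi2,t)\le w$. Since $a\ge0$, we may assume that $R(t)>2w$. Define $t_1\in(t,0)$ by $R(t_1)=2w$. The function
\[
U(\theta,s)=R(s)+\big(a-R(t)+2w\big)\cos\theta
\]
solves \eqref{eq:u} on $[-\frac\pi2,\frac\pi2]\times[t,t_1]$. On the lateral boundary, $u\le w<R(s)=U$. At $s=t$ we have $u\le a\cos\theta+w$, and so
\[
U-u\ge R(t)-w-(R(t)-2w)\cos\theta\ge w>0 .
\]
By Lemma \ref{lem:comparison}, $0\le u(0,t_1)\le U(0,t_1)=a-R(t)+4w$.
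\end{proof}

The following lemma counts the common supporting lines of two crossed needles. It needs no regularity, and its hypotheses are stable under small perturbations of the bodies.

\begin{lemma}\label{lem:needles}
For $i=1,2$, let $e_i,n_i$ be orthonormal vectors, and suppose that $\gamma=|\det(n_1,n_2)|>0$. Let $K_1,K_2$ be convex bodies with
\[
H_{K_i}(\pm n_i)<\gamma/8,\qquad H_{K_i}(\pm e_i)>1/2 .
\]
Then $u_{K_1}-u_{K_2}$ has at most four zeros on $\Sp$.
\end{lemma}

\begin{proof}
By homogeneity it is enough to show that $H_{K_1}-H_{K_2}$ has at most one zero on each side of the parallelogram with vertices $\pm n_1,\pm n_2$. The hypotheses do not depend on the signs of $n_1$ and $n_2$, so we consider only the side
\[
\xi(s)=(1-s)n_1+sn_2,\qquad 0\le s\le1 .
\]
The functions $f_i(s)=H_{K_i}(\xi(s))$ are convex, and $f_1(0)<\gamma/8$, $f_2(1)<\gamma/8$.

Choose the sign of $e_1$ so that $\langle e_1,n_2\rangle=\gamma$, and pick $z\in K_1$ with $\langle z,e_1\rangle>\frac12$. Since $|\langle z,n_1\rangle|<\gamma/8$ and $|\xi(s)|\le1$,
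\[
f_1(s)\ge\langle z,e_1\rangle\,s\gamma+\langle z,n_1\rangle\langle n_1,\xi(s)\rangle>\frac{s\gamma}2-\frac\gamma8 .
\]
In the same way, $f_2(s)>\frac{(1-s)\gamma}2-\frac\gamma8$. Hence $\max\{f_1,f_2\}>\gamma/8$ on $[0,1]$.

Suppose that $f_1(s_*)=f_2(s_*)$. This common value exceeds both $f_1(0)$ and $f_2(1)$. By convexity,
\[
f_1(s)>f_1(s_*)=f_2(s_*)>f_2(s)\qquad\text{for }s_*<s\le1 .
\]
So there is no zero to the right of a zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Let the ovals $\Omega^i_t$ vanish at the points $z_i$ at the times $T_i$. Suppose that at some time $t_*<\min\{T_1,T_2\}$, the function $u_1-u_2$ takes nonzero values of alternating signs at six points in cyclic order.

Take $t_j\to-\infty$. Let $n_i^j$ be a unit vector in whose direction the width of $\Omega^i_{t_j}$ is minimal, and let $e_i^j$ be a unit vector perpendicular to it. We may assume that $n_i^j\to n_i$. If $n_1=\pm n_2$, we rotate the whole flow $\Omega^2_t$ by a small angle. The six strict inequalities at time $t_*$ are preserved. Hence we may assume that $\det(n_1,n_2)\ne0$.

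Put $K_i^j=\Omega^i_{t_j}/R(t_j)$. Note that $z_i/R(t_j)\to0$ and $R(t_j-T_i)/R(t_j)\to1$. Proposition \ref{prop:thin} and Lemma \ref{lem:tips}, applied to the flows $\Omega^i_{t+T_i}-z_i$, give
\[
H_{K_i^j}(\pm n_i^j)\to0,\qquad\liminf_{j\to\infty}H_{K_i^j}(\pm e_i^j)\ge1 .
\]
So we can fix $j$ such that $t_j<t_*$ and $K_1^j,K_2^j$ satisfy the hypotheses of Lemma \ref{lem:needles}.

Approximate $\Omega^1_{t_j}$ and $\Omega^2_{t_j}$ by smooth bodies. Let $\tilde u_1,\tilde u_2$ be the support functions of the flows which start from these bodies at time $t_j$. If the approximation is close enough, then $\tilde u_1-\tilde u_2$ has at most four zeros at time $t_j$, by Lemma \ref{lem:needles}. By \eqref{eq:sandwich}, these flows exist beyond $t_*$, and $\tilde u_1-\tilde u_2$ satisfies the six strict inequalities at time $t_*$. This contradicts Sturm's theorem.
\end{proof}

\section{Construction and uniqueness of ancient ovals}\label{sec:ovals}

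We obtain an ancient oval as a limit of flows starting from long ellipses, as White \cite{White} did for the mean curvature flow. The point is to show that the ellipses need a long time to become round. This follows from the Harnack inequality; compare \cite[(2.6)]{WZ}.

\begin{proposition}\label{prop:existence}
For every $\alpha>\frac13$ there is an ancient oval.
\end{proposition}

\begin{proof}
For $j\ge3$ consider the flow of an ellipse with $\varrho=j$. Along this flow $\varrho\to1$ by Theorem \ref{thm:andrews}, so $\varrho=2$ at some time. Passing to an equivalent flow, we obtain $\Omega^j_t$, $-A_j\le t<0$, which vanishes at the origin at time $0$ and satisfies
\[
A_j>1,\qquad\varrho(\Omega^j_{-A_j})=j,\qquad\varrho(\Omega^j_{-1})=2 .
\]
Let $\beta=\frac1{1+\alpha}$. By \eqref{eq:harnack}, the support function $u^j(\theta,t)$ is concave in the variable $(1+t/A_j)^\beta$. It tends to zero as this variable tends to $1$. Therefore, for $-A_j\le t\le-1$,
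\[
u^j(\theta,t)\le\frac{1-(1-|t|/A_j)^\beta}{1-(1-1/A_j)^\beta}\,u^j(\theta,-1)\le(1+\alpha)|t|\,u^j(\theta,-1).
\]
Here we used $\beta x\le1-(1-x)^\beta\le x$ for $0\le x\le1$. In other words,
\begin{equation}\label{eq:linear}
\Omega^j_{-1}\subset\Omega^j_t\subset(1+\alpha)|t|\,\Omega^j_{-1}.
\end{equation}
Taking $t=-A_j$ gives $j\le2(1+\alpha)A_j$, and so $A_j\to\infty$.

By \eqref{eq:size} and \eqref{eq:linear}, there is a subsequence along which $\Omega^j_{-m}$ converges to a convex body $K^{(m)}$ for every integer $m\ge1$. By \eqref{eq:sandwich}, the flow of $K^{(m+1)}$ reaches $K^{(m)}$ after time $1$. These flows therefore fit together to form a closed ancient flow. It is not a shrinking circle, because $\varrho(K^{(1)})=2$.
\end{proof}

Let $\mathcal K$ be the set of all time slices of all ancient ovals, for the given $\alpha$. It is invariant under translations, rotations, reflections and dilations. After a time translation, any two members of $\mathcal K$ are simultaneous slices of two ancient ovals. So Theorem \ref{thm:four} says that
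\begin{equation}\label{eq:four}
u_K-u_{K'}\ \text{changes sign at most four times for all }K,K'\in\mathcal K .
\end{equation}
The next two lemmas use only \eqref{eq:four} and the invariance of $\mathcal K$.

\begin{lemma}\label{lem:symmetry}
Every $K\in\mathcal K$ is symmetric about the line through a diameter, and about the perpendicular bisector of that diameter.
\end{lemma}

\begin{proof}
We may assume that the diameter has endpoints $(\pm l,0)$. Write $u=u_K$. Since $K$ contains $(l,0)$ and lies in the disc of radius $2l$ about $(-l,0)$,
\[
l\cos\theta\le u(\theta)\le2l-l\cos\theta .
\]
Hence $u(\theta)=l+O(\theta^2)$ as $\theta\to0$, and likewise $u(\pi+\theta)=l+O(\theta^2)$. So the odd function $v(\theta)=u(\theta)-u(-\theta)$ vanishes to second order at $0$ and $\pi$.

Suppose that $v\not\equiv0$. After reflecting $K$ if necessary, $v(\theta_*)>0$ for some $\theta_*\in(0,\pi)$. Choose $0<\varepsilon<v(\theta_*)$, and then a small $\delta>0$. The function $v-\varepsilon\sin\theta$ has the signs $-,+,-,+,-,+$ at the points
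\[
\delta,\quad\theta_*,\quad\pi-\delta,\quad\pi+\delta,\quad2\pi-\theta_*,\quad2\pi-\delta .
\]
But $u(-\theta)+\varepsilon\sin\theta$ is the support function of a translated mirror image of $K$. This contradicts \eqref{eq:four}. Thus $u$ is even.

Now let $v(\theta)=u(\theta)-u(\pi-\theta)$. This function is even, and it satisfies $v(\pi-\theta)=-v(\theta)$ and $v(0)=0$. If $v\not\equiv0$, then after a reflection $v(\theta_*)>0$ for some $\theta_*\in(0,\frac\pi2)$. For $0<\varepsilon<v(\theta_*)$, the function $v-\varepsilon\cos\theta$ has the signs $-,+,-,+,-,+$ at
\[
0,\quad\theta_*,\quad\pi-\theta_*,\quad\pi,\quad\pi+\theta_*,\quad2\pi-\theta_* .
\]
This again contradicts \eqref{eq:four}.
\end{proof}

\begin{lemma}\label{lem:ratio}
Let $K,K'\in\mathcal K$ be symmetric about both coordinate axes. If $u_K(0)/u_K(\frac\pi2)=u_{K'}(0)/u_{K'}(\frac\pi2)$, then $K=\lambda K'$ for some $\lambda>0$.
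\end{lemma}

\begin{proof}
After dilating $K'$, the two support functions agree at all multiples of $\frac\pi2$. If they are not identical, we may assume that $u_K(\theta_*)>u_{K'}(\theta_*)$ for some $\theta_*\in(0,\frac\pi2)$. For small $\varepsilon>0$, the function $u_K-(1+\varepsilon)u_{K'}$ is negative at the multiples of $\frac\pi2$, and positive at $\pm\theta_*$ and $\pi\pm\theta_*$. This gives eight sign changes, contrary to \eqref{eq:four}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Existence is Proposition \ref{prop:existence}. Let $\Omega_t$ be any ancient oval, translated so that it vanishes at the origin at time $0$.

\medskip
\noindent\emph{Step 1: Symmetry.} Take $t_j\to-\infty$. By Lemma \ref{lem:symmetry}, $\Omega_{t_j}$ is symmetric about two perpendicular lines. By uniqueness of the flow, so are all later slices. Hence both lines pass through the origin. A subsequence of these pairs of lines converges, and every slice is symmetric about the limit lines. We take them as the coordinate axes, and put
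\[
l(t)=u(0,t),\qquad m(t)=u(\tfrac\pi2,t),\qquad\sigma(t)=l(t)/m(t).
\]
The body $\Omega_t$ lies between the rhombus with vertices $(\pm l,0)$, $(0,\pm m)$ and the rectangle $[-l,l]\times[-m,m]$. It follows that $\varrho(\Omega_t)\le\sigma+\sigma^{-1}$. Since $\sigma$ is continuous, Proposition \ref{prop:thin} and Theorem \ref{thm:andrews} give, after a rotation by $\frac\pi2$ if necessary,
\begin{equation}\label{eq:sigma}
\lim_{t\to-\infty}\sigma(t)=\infty,\qquad\lim_{t\to0}\sigma(t)=1 .
\end{equation}

\medskip
\noindent\emph{Step 2: Uniqueness.} Let $\Omega'_t$ be another ancient oval normalized in this way, with ratio $\sigma'(t)$. By \eqref{eq:sigma}, for large $j$ there is $s_j<0$ with $\sigma'(s_j)=\sigma(t_j)$. By Lemma \ref{lem:ratio}, $\Omega_{t_j}=\lambda_j\Omega'_{s_j}$ for some $\lambda_j>0$. Comparing the lifespans of these bodies gives $t_j=\lambda_j^{1+\alpha}s_j$. Uniqueness of the flow then yields
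\begin{equation}\label{eq:match}
\Omega_t=\lambda_j\,\Omega'_{\lambda_j^{-1-\alpha}t}\qquad\text{for }t_j\le t<0 .
\end{equation}
Fix $t_*$ with $\sigma(t_*)=2$. Then $\sigma'(\lambda_j^{-1-\alpha}t_*)=2$ for large $j$. By \eqref{eq:sigma}, the set $\{\sigma'=2\}$ is a compact subset of $(-\infty,0)$. So a subsequence of $\lambda_j$ converges to some $\lambda\in(0,\infty)$. Passing to the limit in \eqref{eq:match} shows that the two flows are equivalent.

\medskip
\noindent\emph{Step 3: Entropy.} Fix $q\in(-2,-1)$ with $q\le1-\frac1\alpha$. We have $u\ge\max\{l|\cos\theta|,m|\sin\theta|\}$, and hence $\int_{\Sp}u^q\,d\theta\le Cm^{q+1}/l$ when $l\ge m$. Also $|\Omega_t|\le4lm$. Since power means increase with the exponent,
\[
\E(\Omega_t)\ge\Big(-\frac1q-\frac12\Big)\log\sigma(t)-C\to\infty\qquad\text{as }t\to-\infty .
\]

\medskip
\noindent\emph{Step 4: The case $\alpha\le\frac12$.} The slices are smooth bodies by Theorem \ref{thm:andrews}. Let $p=\kappa^\alpha=-u_t$. Letting $t_0\to-\infty$ in \eqref{eq:harnack}, we see that $p$ is nondecreasing in $t$ and that
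\[
p_{\theta\theta}+p=-\partial_t(u_{\theta\theta}+u)\ge0 .
\]
Thus $p(\cdot,t)$ is a support function. By sublinearity, for $t\le-1$ and $0\le\theta\le\frac\pi2$,
\[
p(\theta,t)\le p(0,-1)\cos\theta+p(\tfrac\pi2,t)\sin\theta .
\]
Suppose that $m(t)$ stays bounded as $t\to-\infty$. Then the monotone function $p(\frac\pi2,t)=-m'(t)$ tends to zero. The point of $\Gamma_t$ with outer normal $\nu(0)$ lies on the $x$-axis, so
\[
m(t)=\int_0^{\pi/2}p(\theta,t)^{-\frac1\alpha}\cos\theta\,d\theta .
\]
By Fatou's lemma,
\[
\liminf_{t\to-\infty}m(t)\ge p(0,-1)^{-\frac1\alpha}\int_0^{\pi/2}(\cos\theta)^{1-\frac1\alpha}\,d\theta=\infty,
\]
a contradiction. Hence $m(t)\to\infty$, and $l(t)\to\infty$ by \eqref{eq:sigma}. The inscribed rhombi exhaust the plane, which proves (1).

\medskip
\noindent\emph{Step 5: The case $\alpha>\frac12$.} For $\alpha\le1$, the flow constructed in \cite[Theorem 1.1]{BCNSWW} is an ancient oval in a slab, so (2) follows from Step 2.

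For $\alpha>1$ we recall the example in \cite{CS2}. The function $|\cos\theta|^{-1/\alpha}$ is integrable and $\pi$-periodic. It is therefore the radius of curvature of a convex body $G$. For $t<0$, the boundary of $G+([t,-t]\times\{0\})$ consists of two static segments and two caps moving with unit speed. On the caps both $\kappa^\alpha$ and the normal velocity equal $|\cos\theta|$, which vanishes at the junctions. So this is an $\alpha$-CSF, and it extends to an ancient oval by Theorem \ref{thm:andrews}. On a cap, at a small distance $s$ from a segment, the curvature is comparable to $s^{1/(\alpha-1)}$. Hence the curve is not $C^\infty$, and (3) follows from Step 2.
\end{proof}

\section{Classification of non-compact ancient solutions}\label{sec:noncompact}

In this section $\alpha>0$ is arbitrary. As in \cite{BCNSWW}, rigidity will come from the Harnack inequality. We transfer that inequality from closed flows by approximation, and combine it with the fact that the ends of the curve hardly move. We do not need any convergence theorem for non-compact flows.

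Let $\Omega_t$, $t<T$, be an ancient $\alpha$-CSF. The recession cone of a closed convex set $K$ is $C(K)=\{e:K+e\subset K\}$. A vector belongs to it as soon as $K$ contains one ray in that direction.

\begin{lemma}\label{lem:cone}
The cone $C(\Omega_t)$ does not depend on $t$.
\end{lemma}

\begin{proof}
Fix $t_1<T$ and choose the origin so that $B_\rho\subset\inte\Omega_{t_1}$ for some $\rho>0$. Let $s<t\le t_1$. Clearly $C(\Omega_t)\subset C(\Omega_s)$. Conversely, if $e\in C(\Omega_s)$, then $B_\rho+re\subset\inte\Omega_s$ for all $r\ge0$. When $t-s<\rho^{1+\alpha}/(1+\alpha)$, comparison with circles gives $re\in\Omega_t$ for all $r\ge0$, so that $e\in C(\Omega_t)$. Thus the cone is locally constant in time.
\end{proof}

Denote this cone by $C$. The flow is closed exactly when $C=\{0\}$. If $C$ contains a line, then $\Omega_t$ is a half-plane because $\Gamma_t$ is connected, and the flow is a static line. From now on we exclude these two cases. After a rotation, there is $\theta_0\in(0,\frac\pi2]$ such that
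\[
C=\{e:\langle e,\nu(\theta)\rangle\le0\text{ for }|\theta|\le\theta_0\}.
\]
The support function $u(\theta,t)$ is finite for $|\theta|<\theta_0$, and these values determine $\Omega_t$. It is also continuous in $(\theta,t)$ there, since the supporting points stay bounded for $(\theta,t)$ in a compact set.

Fix $t_0<t_1<T$. Choose smooth bodies $K^j$ with $K^j\subset\inte K^{j+1}$ and $\bigcup_jK^j=\inte\Omega_{t_0}$. Let $u^j$ be the support function of the flow which starts from $K^j$ at time $t_0$. The interior of $\Omega_{t_0}$ contains a half-strip. By Lemma \ref{lem:strip}, for all large $j$ these flows exist on $[t_0,t_1]$ and contain a common disc. We choose the origin so that this disc is $B_\rho$. By comparison, $u^j$ increases with $j$, and
\begin{equation}\label{eq:v}
\rho\le v:=\lim_{j\to\infty}u^j\le u\qquad\text{on }(-\theta_0,\theta_0)\times[t_0,t_1].
\end{equation}

\begin{lemma}\label{lem:ends}
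As $\theta\to\pm\theta_0$, we have $u(\theta,t_0)-v(\theta,t_1)\to0$. In particular, $u(\theta,t_0)-u(\theta,t_1)\to0$.
\end{lemma}

\begin{proof}
Both differences are nonnegative, and the second is at most the first. We treat the limit $\theta\to\theta_0$; the other one is symmetric.

The vector $e=\nu(\theta_0+\frac\pi2)$ belongs to $C$. We use coordinates $(x,y)$ in the basis $e,\nu(\theta_0)$. For $\theta=\theta_0-\delta$ we have $\nu(\theta)=(-\sin\delta,\cos\delta)$. Let $(x_\delta,y_\delta)$ be a supporting point of $\Omega_{t_0}$ with this normal. It maximizes $y-x\tan\delta$ on $\Omega_{t_0}$. Hence $x_\delta$ does not decrease as $\delta$ decreases, and there is $A>0$ with $x_\delta\ge-A$ for all small $\delta$. Comparing with the point $(0,\rho)$ gives $y_\delta\ge\rho-A\tan\delta\ge0$ for small $\delta$.

The set $\Omega_{t_0}$ contains the rays in direction $e$ which start at $(x_\delta,y_\delta)$ and at $(0,-\rho)$. By convexity, it contains the half-strip
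\[
\{x\ge x_\delta+A,\ \ y_\delta-\rho\le y\le y_\delta\}.
\]
Given $\varepsilon\in(0,\frac\rho4)$, let $L$ be the constant of Lemma \ref{lem:strip} for the radii $\frac\rho2-2\varepsilon<\frac\rho2-\varepsilon$ and for $\tau=t_1-t_0$. It does not depend on $\delta$. The rectangle with half-sides $L$ and $\frac\rho2-\varepsilon$ centered at
\[
z=(x_\delta+A+L+1,\ y_\delta-\tfrac\rho2)
\]
lies in $\inte\Omega_{t_0}$, and hence in $K^j$ for large $j$. Therefore
\[
v(\theta,t_1)\ge\langle z,\nu(\theta)\rangle+\tfrac\rho2-2\varepsilon\ge u(\theta,t_0)-(A+L+1)\sin\delta-2\varepsilon .
\]
Now let $\delta\to0$ and then $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:approx}
We have $v=u$ on $(-\theta_0,\theta_0)\times[t_0,t_1)$.
\end{lemma}

\begin{proof}
For $\lambda>1$, the function
\[
U^j(\theta,t)=\lambda\,u^j\big(\theta,t_0+\lambda^{-1-\alpha}(t-t_0)\big)
\]
solves \eqref{eq:u}. Since $u^j$ decreases in time and $u^j\ge\rho$,
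\[
U^j\ge u^j+(\lambda-1)\rho\qquad\text{on }\Sp\times[t_0,t_1].
\]
By Lemma \ref{lem:ends}, every $\theta_1<\theta_0$ sufficiently close to $\theta_0$ satisfies
\[
v(\pm\theta_1,t_1)+(\lambda-1)\rho>u(\pm\theta_1,t_0).
\]
Fix such a $\theta_1$. For large $j$ and all $t\in[t_0,t_1]$,
\[
U^j(\pm\theta_1,t)\ge u^j(\pm\theta_1,t_1)+(\lambda-1)\rho>u(\pm\theta_1,t_0)\ge u(\pm\theta_1,t).
\]
By Dini's theorem, $u^j(\cdot,t_0)\to u(\cdot,t_0)$ uniformly on $[-\theta_1,\theta_1]$. So $U^j>u$ on this interval at time $t_0$, for large $j$. Lemma \ref{lem:comparison} gives $u\le U^j$ on $[-\theta_1,\theta_1]\times[t_0,t_1]$.

Letting $\theta_1\to\theta_0$, we conclude that
\[
u\big(\theta,t_0+\lambda^{1+\alpha}(t-t_0)\big)\le\lambda\,v(\theta,t)
\]
whenever $|\theta|<\theta_0$ and the time on the left lies in $[t_0,t_1]$. As $\lambda\to1$ we obtain $u\le v$. The reverse inequality is \eqref{eq:v}.
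\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noncompact}]
Fix $s<t<T$, and apply the construction above with $t_0<s<t<t_1$. Put $c=\big(\frac{t-t_0}{s-t_0}\big)^{\frac1{1+\alpha}}$. By \eqref{eq:harnack}, the function $g=c\,u^j(\cdot,s)-u^j(\cdot,t)$ satisfies $g_{\theta\theta}+g\ge0$. In the variable $\xi=\tan\theta$ we have
\[
\frac{d^2}{d\xi^2}\Big(\frac g{\cos\theta}\Big)=\cos^3\theta\,(g_{\theta\theta}+g),
\]
so $g/\cos\theta$ is a convex function of $\xi$. A change of origin only adds an affine function of $\xi$ to it. Let $j\to\infty$, using Lemma \ref{lem:approx}, and then let $t_0\to-\infty$, so that $c\to1$. We find that
\[
D(\xi)=\frac{u(\theta,s)-u(\theta,t)}{\cos\theta}
\]
is convex for $|\xi|<\tan\theta_0$. It is also nonnegative. By Lemma \ref{lem:ends}, applied with the times $s$ and $t$, we have $D(\xi)=o(\sqrt{1+\xi^2})$ at both ends of this interval.

If $\theta_0<\frac\pi2$, these properties force $D\equiv0$ for all $s<t$. Then the flow is static and $\kappa\equiv0$, so $\Gamma_t$ is a line, which we have excluded. Hence $\theta_0=\frac\pi2$. A convex function on $\R$ with sublinear growth is constant. Thus $\Omega_t=\Omega_s-(D,0)$, and all slices are horizontal translates of one another.

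By \eqref{eq:flow}, it follows that $\kappa^\alpha=V(t)\cos\theta$, where $V(t)$ is the speed of translation. Since the shape is fixed and is not a line, $V$ is a positive constant. After a parabolic dilation $V=1$. The arc with $|\theta|<\frac\pi2$ then has radius of curvature $(\cos\theta)^{-1/\alpha}$, which determines it up to translation. If $\alpha\le1$, this arc has infinite length in both directions, so it is the whole curve. If $\alpha>1$, it has finite length. The rest of the curve then has normal angle $\pm\frac\pi2$, and consists of two half-lines. In both cases the flow is unique up to equivalence.
\end{proof}

\end{document}
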